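\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathfrak{C}}
\newcommand{\lk}{\prec_{\K}}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\tp}{\operatorname{ga-tp}}
\newcommand{\gaS}{\operatorname{ga-S}}
\newcommand{\Sat}{\operatorname{Sat}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\rest}{\restriction}

\begin{document}

\title[Categoricity from a successor without tameness]{Shelah's Categoricity Conjecture from a large successor for Abstract Elementary Classes with Amalgamation}
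\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that the tameness hypothesis can be deleted from the form of Shelah's Categoricity Conjecture obtained by Grossberg and VanDieren, and we lower its thresholds. Let $H_1=\beth_{(2^{\LS(\K)})^+}$.

\begin{theorem}\label{main}
Let $\K$ be an abstract elementary class with the amalgamation property. If $\K$ is categorical in a successor cardinal $\lambda>\beth_{H_1}$, then $\K$ is categorical in every $\mu\geq H_1$.
\end{theorem}

The downward half needs less, and answers a question of Baldwin:

\begin{theorem}\label{down}
Let $\K$ be an abstract elementary class with the amalgamation property. If $\K$ is categorical in a successor cardinal $\lambda>H_1$, then $\K$ is categorical in every $\mu$ with $H_1\leq\mu\leq\lambda$.
\end{theorem}
\end{abstract}

\maketitle

\section*{Introduction}

Morley \cite{Mo1} proved that a countable first-order theory which is categorical in one uncountable cardinal is categorical in all of them. Much of the theory of abstract elementary classes (AECs) grew out of the search for an analogue. Put $h(\kappa)=\beth_{(2^\kappa)^+}$, $H_1=h(\LS(\K))$ and $H_2=h(H_1)$. Then $H_1<\beth_{H_1}<H_2$.

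\begin{conjecture}[Shelah's Categoricity Conjecture]\label{conj}
If an AEC $\K$ is categorical in some $\lambda\geq H_1$, then it is categorical in every $\mu\geq H_1$.
\end{conjecture}

For classes with amalgamation, Shelah \cite{Sh99} transferred categoricity from a successor $\lambda>H_2$ down to $H_2$. Grossberg and VanDieren supplied the upward direction for \emph{$\chi$-tame} classes, in which Galois-types are determined by their restrictions to models of cardinality $\chi$. Up to the value they use for the Hanf number, their result reads as follows.

\begin{fact}[\cite{GV1}]\label{gv}
Let $\K$ have amalgamation and joint embedding and be $\chi$-tame for some $\chi\leq H_2$. If $\K$ is categorical in a successor $\lambda>H_2$, then $\K$ is categorical in every $\mu>H_2$.
\end{fact}

Later work has gone in three directions.
\begin{itemize}
\item \emph{Tame classes.} The upward transfer needs only one successor cardinal \cite{GV2}. For $\LS(\K)$-tame classes with amalgamation, Vasey \cite{Va1} lowered the threshold to $H_1$, and he removed the successor hypothesis when the class also has primes.
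\item \emph{Additional set theory.} Assuming $2^\kappa<2^{\kappa^+}$ for all $\kappa$, Vasey \cite{Va3} proved Conjecture \ref{conj} for classes with amalgamation, building on joint work with Shelah \cite{SV}. The latter paper also proves an eventual form of the conjecture from a proper class of strongly compact cardinals.
\item \emph{ZFC, without a bound.} A recent preprint of OpenAI \cite{OA1} proves that an AEC categorical in unboundedly many cardinals is categorical on a tail. This gives some threshold depending only on $\LS(\K)$, but the threshold comes from the Replacement axiom and no bound on it is given. A companion preprint \cite{OA2} shows under CH that Conjecture \ref{conj} fails for a class without amalgamation.
\end{itemize}
Esp\'indola \cite{Es} has announced the conjecture for all AECs. That statement conflicts with the example in \cite{OA2}, and we do not use it.

To our knowledge, two questions about Shelah's theorem remained open in ZFC. The first is whether categoricity goes up from a successor above some explicit threshold, without tameness. The second, asked by Baldwin \cite[Problem D.1(5)]{Ba}, is whether the downward transfer reaches $H_1$. Theorems \ref{main} and \ref{down} answer both. Tameness becomes a conclusion (Corollary \ref{tame}), as conjectured in \cite[Conjecture 1.5]{GV2}.

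We do not obtain the whole of Conjecture \ref{conj} for classes with amalgamation. Our proofs do not cover categoricity in a limit cardinal, or the upward transfer from a successor below $\beth_{H_1}$. Section \ref{s:open} says what can be done in these cases for tame classes, using \cite{OA1}.

Theorem \ref{down} is proved by moving Vaughtian pairs upward. For Theorem \ref{main} we replace models by Ehrenfeucht--Mostowski functors, and embeddings by natural transformations. A natural transformation automatically extends when the index order is enlarged. This lets us place an arbitrary amalgam next to a standard one inside a single model. A club argument then does the work for which \cite{SV,Va3} use the weak diamond.

Several ingredients come from earlier work. Finite cubes of models, and the exchange of one dimension for one cardinal, belong to Shelah's theory of excellence \cite{Sh83,Sh09,SV}. Building a large model from cubes indexed by the finite subsets of a basis follows Zilber \cite{Zi}. Enlarging a base until an extension is dominated goes back to Makkai and Shelah \cite{MS}, and is applied to Vaughtian pairs in \cite{Va1}. Shelah \cite{Sh99} extracted maps between Ehrenfeucht--Mostowski models by Morley's method in order to prove weak tameness. Marked cubes presented by linear orders also appear in \cite{OA1}, which is the closest work in spirit. Theorems \ref{main} and \ref{down} do not depend on that preprint.

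\section{Background}\label{s:background}

We refer to \cite{Ba} for Galois-types, saturation and universal extensions.

Under amalgamation, embeddability into a common model is an equivalence relation, and its classes are AECs. A class with a model of cardinality at least $H_1$ has arbitrarily large models. So if $\K$ is categorical in some $\lambda\geq H_1$, a single class contains all models of cardinality at least $H_1$. It therefore suffices to prove both theorems under the following hypothesis, which is in force through Section \ref{s:up}.

\begin{hypothesis}\label{hyp}
$\K$ has amalgamation, joint embedding and no maximal models, and $\K$ is categorical in a successor cardinal $\lambda>\LS(\K)$.
\end{hypothesis}

We work in a monster model $\C$. Adding for each $n$ a sort for $n$-tuples, with its projections, affects neither the hypotheses nor the conclusions. So \emph{we treat finite tuples as elements}.

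For $\mu>\LS(\K)$, let $\Sat_\mu$ be the class of saturated models of cardinality $\mu$. For $M,N\in\K_\mu$, we say that $N$ is \emph{limit over} $M$ if it is the union of a continuous chain $\langle M_i\mid i<\delta\rangle$, with $\delta<\mu^+$ a limit ordinal, $M_0=M$, and $M_{i+1}$ universal over $M_i$.

The next fact collects the superstability theory of categorical classes, due to Shelah, Villaveces, VanDieren and Vasey. It is a theorem of ZFC.

\begin{fact}[{\cite[Sections 4 and 5]{Va2}, \cite[Section 2]{Va3}}]\label{ss}
The model in any categoricity cardinal above $\LS(\K)$ is saturated. Moreover, the following hold whenever $\LS(\K)<\mu<\lambda$.
\begin{enumerate}
\item The $\mu$-saturated models form an AEC with L\"owenheim--Skolem number $\mu$.
\item Every $M\in\K_\mu$ has a limit model over it. Such models are saturated, and any two are isomorphic over $M$.
\item There is an invariant, monotone and transitive relation ``$q\in\gaS(N)$ does not fork over $M$'', for $M\lk N$ in $\Sat_\mu$. Every type over $M$ has exactly one nonforking extension to $N$, which is algebraic only if the original type is.
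\item \emph{(Local character)} If $\langle M_i\mid i\leq\delta\rangle$ is a continuous chain in $\Sat_\mu$, with $\delta<\mu^+$ a limit ordinal and $M_{i+1}$ universal over $M_i$, then every type over $M_\delta$ does not fork over some $M_i$ with $i<\delta$.
\item \emph{(Symmetry)} Let $M\in\Sat_\mu$. Suppose $\tp(c/N)$ does not fork over $M$ for some $N\in\Sat_\mu$ containing $M\cup\{a\}$. Then $\tp(a/N')$ does not fork over $M$ for some $N'\in\Sat_\mu$ containing $M\cup\{c\}$.
\end{enumerate}
\end{fact}

\begin{definition}
Let $M\in\Sat_\mu$. A type $p\in\gaS(M)$ is \emph{minimal} if it has exactly one non-algebraic extension to each $N\in\Sat_\mu$ extending $M$.
\end{definition}

For $\mu<\lambda$, this extension is the nonforking one, and it is again minimal. The following consequences of Fact \ref{ss} are standard.

\begin{lemma}\label{conjugate}
Let $\LS(\K)<\mu<\lambda$ and $M\lk N$ in $\Sat_\mu$.
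\begin{enumerate}
\item \emph{(Conjugation)} If $q_1,q_2\in\gaS(N)$ do not fork over $M$, there is $f:N\cong M$ with $f(q_\ell)=q_\ell\rest M$ for $\ell=1,2$.
\item If $N$ is limit over $M$, every non-algebraic type over $M$ has a minimal extension to $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) First let $N$ be limit over $M$. By local character there is $M^-\in\Sat_\mu$ such that $M$ is limit over $M^-$ and neither $q_\ell$ forks over $M^-$. Any isomorphism $N\cong M$ over $M^-$ works, by uniqueness of nonforking extensions. In general, take $N'$ limit over $N$ and apply this case to $M\lk N'$ and to $N\lk N'$.

(2) A non-algebraic type that is not minimal has a non-algebraic forking extension. If no extension of the given type were minimal, we could build an increasing sequence $q_k\in\gaS(M_k)$, $k<\omega$, with $M_{k+1}$ limit over $M_k$ and $q_{k+1}$ forking over $M_k$. An increasing $\omega$-sequence of types has an upper bound, and this contradicts local character. So there is a minimal extension. We may take its domain to be limit over $M$, and hence to be $N$.
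\end{proof}

The next fact is \cite[Theorem 4.1]{GV1}, applied to a sufficiently long chain of submodels of $N$.

\begin{fact}\label{gvsat}
Let $\K'$ be an AEC with amalgamation in $\mu\geq\LS(\K')$, let $M\in\K'_\mu$, and let $p\in\gaS(M)$. Suppose that $p$ has exactly one non-algebraic extension to each extension of $M$ in $\K'_\mu$. Suppose also that whenever $M\prec N_0\precneqq N_1$ in $\K'_\mu$, some element of $N_1\setminus N_0$ realizes $p$. Then every $N\in\K'$ extending $M$ with $\|N\|>\mu$ realizes all types over $M$.
\end{fact}

\begin{fact}[{Weak tameness; \cite[II.2.3]{Sh99}, \cite[Theorem 11.15]{Ba}}]\label{wtame}
If $\lambda\geq H_1$, there is $\chi$ with $\LS(\K)<\chi<H_1$ such that, for $\chi\leq\theta<\lambda$, types over members of $\Sat_\theta$ are determined by their restrictions to submodels of cardinality $\chi$.
\end{fact}

Finally we need Morley's method. Part (1) below is the iterated use of the Erd\H os--Rado theorem in \cite{Mo2}. Part (2) is its usual consequence for Galois-types \cite{Sh99}.

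\begin{fact}\label{morley}
\begin{enumerate}
\item Let $\kappa$ be infinite. Suppose that for each infinite cardinal $\theta<h(\kappa)$ the finite subsets of $\theta$ are colored, with all colors taken from one set of size $2^\kappa$. Then there are colors $d_n$, $n<\omega$, with the following property: for every $n$, some $\theta$ has an $n$-element subset $u$ such that each $v\subseteq u$ has color $d_{|v|}$.
\item If a type over $M\in\K_{\LS(\K)}$ is omitted in extensions of $M$ of arbitrarily large cardinality below $H_1$, then it is omitted in extensions of arbitrarily large cardinality.
\end{enumerate}
\end{fact}

\section{Vaughtian Pairs}\label{s:vp}

In this section $\kappa$ and $\mu$ lie strictly between $\LS(\K)$ and $\lambda$.

\begin{lemma}\label{absorb}
Let $M\in\Sat_\mu$, let $p\in\gaS(M)$ be minimal, let $a\in\C$, and let $|A|\leq\mu$. There is $M'$ limit over $M$ such that $\tp(a/M')$ does not fork over $M$, and every realization of $p$ in $A$ belongs to each member of $\Sat_\mu$ that contains $M'\cup\{a\}$.
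\end{lemma}

\begin{proof}
Let $A\subseteq\{c_i\mid i<\mu\}$. Build a continuous chain $\langle M_i\mid i\leq\mu\rangle$, with $M_0=M$ and $M_{i+1}$ limit over $M_i$, such that $\tp(a/M_i)$ does not fork over $M$. Put $c_i$ into $M_{i+1}$ whenever these requirements allow it. At limit stages nonforking follows from local character and transitivity. Let $M'=M_\mu$.

Suppose that $c_i$ realizes $p$ and lies outside some $N\in\Sat_\mu$ containing $M'\cup\{a\}$. By minimality, $\tp(c_i/N)$ does not fork over $M'$. By symmetry and transitivity there is $N'\in\Sat_\mu$ containing $M'\cup\{c_i\}$ such that $\tp(a/N')$ does not fork over $M$. Hence $c_i$ was put into $M_{i+1}\subseteq N$, a contradiction.
\end{proof}

\begin{definition}
A \emph{Vaughtian pair in $\mu$ for $p$} is a pair $M\precneqq_{\K}N$ in $\Sat_\mu$ such that $p\in\gaS(M)$ is minimal and is omitted in $N$.
\end{definition}

\begin{lemma}\label{extend}
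Let $M\in\Sat_\mu$, let $p\in\gaS(M)$ be minimal, and let $a\notin M$. Suppose that some member of $\Sat_\mu$ containing $M\cup\{a\}$ omits $p$. Then for every $N\in\K_\mu$ containing $M\cup\{a\}$ there is a Vaughtian pair $(M',N')$ in $\mu$ for the non-algebraic extension of $p$, with $M'$ limit over $M$, $N'$ limit over $N$, and $a\notin M'$.
\end{lemma}

\begin{proof}
Let $M_0=M$ and $N_0=N$. Obtain $M_{k+1}$ from Lemma \ref{absorb} applied to $M_k$, $a$, the set $N_k$, and the non-algebraic extension of $p$ to $M_k$. Let $N_{k+1}$ be limit over $N_k$ and contain $M_{k+1}$.

The type $\tp(a/M_{k+1})$ does not fork over $M$, so $a\notin M_{k+1}$. By conjugation, some member of $\Sat_\mu$ containing $M_{k+1}\cup\{a\}$ has no realization of $p$ outside $M_{k+1}$. Hence every realization of $p$ in $N_k$ lies in $M_{k+1}$. Take $M'=\bigcup_kM_k$ and $N'=\bigcup_kN_k$.
\end{proof}

Without tameness, a minimal type need not stay minimal in larger cardinals. The next proof therefore changes the type at each cardinal.

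\begin{theorem}\label{vpup}
If there is a Vaughtian pair in $\kappa_0$, where $\LS(\K)<\kappa_0<\lambda$, then there is one in every $\mu$ with $\kappa_0\leq\mu<\lambda$.
\end{theorem}

\begin{proof}
Fix a Vaughtian pair $(M_{\kappa_0},N_{\kappa_0})$ for $p_{\kappa_0}$, and fix $a\in N_{\kappa_0}\setminus M_{\kappa_0}$. By induction on $\mu$ we construct Vaughtian pairs $(M_\mu,N_\mu)$ in $\mu$ for types $p_\mu$, with $a\notin M_\mu$. The models and the types increase with $\mu$.

To have upper bounds for our chains of types, we fix $c\in\C$ and carry along an increasing sequence of embeddings $g$ of the base models into $\C$. We require the current type over the current base $M$ to be $g^{-1}(\tp(c/g[M]))$. When the type is extended, $g$ can be extended to match. At a limit stage the union of the embeddings defines a non-algebraic upper bound, and we always use this one.

Let $\mu>\kappa_0$. We first find $M^*\lk N^*$ in $\Sat_\mu$, extending the earlier pairs and with $a\notin M^*$, and a non-algebraic $p^*\in\gaS(M^*)$ extending the earlier types, such that
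\begin{equation}\label{omit}
\text{no element of $N^*\setminus M^*$ realizes all the $p_\kappa$ with $\kappa_0\leq\kappa<\mu$.}
\end{equation}
If $\mu$ is a limit cardinal, take unions. They are saturated by Fact \ref{ss}(1). If $\mu=\kappa^+$, start from $(M_\kappa,N_\kappa)$ and apply Lemma \ref{extend} $\mu$ times, taking unions at limit stages. Each pair in this chain is Vaughtian for the non-algebraic extension of $p_\kappa$. Let $(M^*,N^*)$ be the union of the chain. Both models are saturated because the steps are universal.

Now choose $M'$ limit over $M^*$ such that $\tp(a/M')$ does not fork over $M^*$. Let $p'\in\gaS(M')$ be a minimal extension of $p^*$, and let $q\in\gaS(M')$ be its nonforking extension. By conjugation there is an automorphism $f$ of $\C$ with $f[M']=M^*$, $f(a)=a$ and $f(q)=p^*$.

For $\kappa_0\leq\kappa<\mu$, both $p'$ and $q$ are non-algebraic extensions of the minimal type $p_\kappa$. So they agree on every submodel of $M'$ of cardinality $\kappa$, and in particular on $f^{-1}[M_\kappa]$. Thus $f(p')$ extends every $p_\kappa$. By \eqref{omit}, $N^*$ omits $f(p')$. So $f^{-1}[N^*]$ contains $M'\cup\{a\}$ and omits $p'$. Apply Lemma \ref{extend} to $M'$, $p'$, $a$ and a model containing $N^*\cup M'$. This gives $(M_\mu,N_\mu)$ and $p_\mu$.
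\end{proof}

\begin{corollary}\label{novp}
There is no Vaughtian pair in any $\mu$ with $\LS(\K)<\mu<\lambda$.
\end{corollary}

\begin{proof}
By Theorem \ref{vpup} we may assume that $\lambda=\mu^+$. Let $(M,N)$ be a Vaughtian pair for $p$. By conjugation, every $M'\in\Sat_\mu$ extending $M$ has a proper extension in $\Sat_\mu$ with no new realization of $p$. A continuous chain of length $\lambda$ gives a model of cardinality $\lambda$ that omits $p$. But that model is saturated.
\end{proof}

Theorem \ref{down} is contained in the following statement, since saturated models of equal cardinality are isomorphic.

\begin{theorem}\label{downsat}
Every $\LS(\K)^+$-saturated model of cardinality at most $\lambda$ is saturated. There is $\chi_0<H_1$ such that every model of cardinality at least $\chi_0$ is $\LS(\K)^+$-saturated.
\end{theorem}

\begin{proof}
Let $N$ be $\mu$-saturated, with $\LS(\K)<\mu<\|N\|\leq\lambda$. Every submodel of $N$ of cardinality $\mu$ lies in some $M\lk N$ with $M\in\Sat_\mu$. There is a minimal type over $M$, by Lemma \ref{conjugate}(2) and uniqueness of saturated models. By Corollary \ref{novp}, Fact \ref{gvsat} applies to this type in the class of $\mu$-saturated models. Hence $N$ is $\mu^+$-saturated. The first assertion follows by induction on $\mu$.

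No type over a model of cardinality $\LS(\K)$ is omitted in an extension of cardinality $\lambda$. By Fact \ref{morley}(2), for each such type the extensions omitting it have cardinalities bounded below $H_1$. Up to isomorphism there are at most $2^{\LS(\K)}$ such types, and $H_1$ has cofinality $(2^{\LS(\K)})^+$. So one bound works for all of them.
\end{proof}

\section{Points and Blueprints}\label{s:blue}

From here through Section \ref{s:up} we assume that $\lambda>\beth_{H_1}$. Fix $\chi$ as in Fact \ref{wtame}, a model $M_*\in\Sat_\chi$, and a minimal type $p\in\gaS(M_*)$. Call a cardinal $\kappa$ \emph{small} if $\chi\leq\kappa<H_1$. As $H_1$ is a strong limit, if $\kappa$ is small then $\kappa^+$ is small and $h(\kappa)<\lambda$.

\begin{definition}
A \emph{point} is a realization of $p$. For $A\subseteq\C$, let $\cl(A)$ be the set of points $c$ with the following property: for some $A_0\subseteq A$ with $|A_0|\leq\chi$, every member of $\Sat_\chi$ containing $M_*\cup A_0$ contains $c$.
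\end{definition}

This operation is monotone and is invariant under embeddings over $M_*$. A $\lambda$-saturated model containing $M_*\cup A$ contains $\cl(A)$.

\begin{lemma}\label{points}
\begin{enumerate}
\item If $M_*\lk M\precneqq_{\K}N$ and both $M$ and $N$ are $\lambda$-saturated, then $N\setminus M$ contains a point.
\item If $M_*\lk M\in\Sat_\theta$ with $\chi\leq\theta<\lambda$, then $p$ has exactly one non-algebraic extension to $M$.
\item Let $M$ be as in (2), let $\bar b$ be a finite tuple, and let $|A|\leq\theta$. There is $M'\in\Sat_\theta$ extending $M$ such that $\tp(\bar b/M')$ does not fork over $M$ and every point of $A$ lies in $\cl(M'\cup\bar b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $a\in N\setminus M$. Build chains $M_k\lk M$ and $N_k\lk N$, $k<\omega$, of models of cardinality $\chi$, with universal steps. Arrange that $M_*\lk M_k\lk N_k$, $a\in N_0$ and $N_k\cap M\subseteq M_{k+1}$. The unions $M_\omega\precneqq_{\K}N_\omega$ are in $\Sat_\chi$, and $N_\omega\cap M=M_\omega$. By Corollary \ref{novp}, $N_\omega\setminus M_\omega$ contains a point.

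(2) For existence, apply (1) to two distinct nested extensions of $M$ of cardinality $\lambda$. Two non-algebraic extensions of $p$ agree on all submodels of cardinality $\chi$, so they are equal by Fact \ref{wtame}.

(3) By (2), the non-algebraic extension of $p$ to $M$ is minimal. Take $M'$ from Lemma \ref{absorb}. It suffices to show that a point $c\notin\cl(M'\cup\bar b)$ lies outside some member of $\Sat_\theta$ containing $M'\cup\bar b$.

Choose $N\in\Sat_\theta$ containing $M'\cup\bar b$, and a point $d\notin N$. Let $M_*\lk M^-\lk M'$ with $\|M^-\|=\chi$. There are $P,Q\in\Sat_\chi$ containing $M^-\cup\bar b$, with $c\notin P$ and $d\notin Q$. A point outside $P\cup Q$ has the type of $c$ over $P$ and the type of $d$ over $Q$. Hence $\tp(c\bar b/M^-)=\tp(d\bar b/M^-)$. By Fact \ref{wtame}, $\tp(c\bar b/M')=\tp(d\bar b/M')$. An automorphism fixing $M'\cup\bar b$ and sending $d$ to $c$ carries $N$ to the required model.
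\end{proof}

\begin{definition}
A \emph{blueprint} is a functor $X$ from linear orders (with order embeddings) to $\K$ (with $\K$-embeddings) that preserves directed colimits. Its \emph{size} is $\chi+\sum_{n<\omega}\|X(n)\|$. A \emph{map} of blueprints is a natural transformation.

A \emph{shift} is a functor $\Theta$ from linear orders to linear orders that preserves directed colimits, together with a natural embedding $\eta:\id\to\Theta$. Its \emph{size} is $\chi+\sum_{n<\omega}|\Theta(n)|$. We write $X\Theta$ for the blueprint $J\mapsto X(\Theta(J))$.
\end{definition}

Blueprints, shifts and maps are determined by their restrictions to finite orders, and any functor or natural transformation on finite orders extends. We write $X(I)\lk X(J)$ when $I\subseteq J$. Chains of blueprints have colimits, computed pointwise. For $\kappa\geq\chi$, any $\kappa$ elements of the models $X(n)$ lie in a sub-blueprint of size at most $\kappa$: choose its values by induction on $n$.

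The embedding $\eta$ gives a canonical map $X\to X\Theta$. \emph{Every map $f:X\to Y$ gives a map $f\Theta:X\Theta\to Y\Theta$ extending $f$.} A composite $\Phi\Theta$ of shifts is a shift, with a canonical embedding $\Phi\eta:\Phi\to\Phi\Theta$. The colimit of a chain of such embeddings is again a shift.

We use Fact \ref{morley}(1) in the following way, which we call \emph{extraction}. Let finitely many blueprints $X$ of size at most $\kappa$ be given. Suppose that for each infinite cardinal $\theta<h(\kappa)$ we have a \emph{sample}: a model $N$, embeddings $f_X:X(\theta)\to N$, and finitely many submodels $P\lk N$. For finite $u\subseteq\theta$ choose enumerated models $N_u\lk N$ and $P_u\lk P$, of cardinality at most $\kappa$ and increasing with $u$, with $P_u\subseteq N_u$ and $f_X[X(u)]\subseteq N_u$. They may be required to contain any $\kappa$ prescribed elements. Color $u$ by the isomorphism type of all these enumerated data on the subsets of $u$, identifying $X(v)$ with $X(|v|)$.

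The colors $d_n$ then define a blueprint $W$ of size at most $\kappa$, a sub-blueprint for each $P$, and maps $X\to W$. For each $n$, the resulting data on the subsets of $n$ are isomorphic to the data on the subsets of some $u$ in some sample. In particular, equalities, inequalities and inclusions that hold among these data in all samples hold in $W$.

Extraction from large extensions of $M_*$ gives a blueprint $F$ of size $\chi$, with $M_*\lk F(\emptyset)$ and $\|F(J)\|\geq|J|$. \emph{From now on every blueprint is equipped with a map from $F$, and maps commute with these.} Thus it makes sense to speak of points in $X(J)$. If $X$ has small size and $|J|=\lambda$, then $X(J)$ has cardinality $\lambda$ and is saturated.

\begin{lemma}\label{universal}
\begin{enumerate}
\item For any $\kappa\geq\chi$, maps $X\to Y_1$ and $X\to Y_2$ of blueprints of size at most $\kappa$ have an amalgam of size at most $\kappa$.
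\item Let $\kappa$ be small, and let $X\to Z$ be a map of blueprints of size at most $\kappa$. There are a shift $\Theta$ of size at most $\kappa$ and a map $Z\to X\Theta$ over $X$, meaning that the composite $X\to Z\to X\Theta$ is canonical.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Amalgamate $Y_1(\theta)$ and $Y_2(\theta)$ over $X(\theta)$, and extract.

(2) Let $\theta<h(\kappa)$. The model $X(\theta+\lambda)$ is saturated and $\|Z(\theta)\|<\lambda$, so there is $f:Z(\theta)\to X(\theta+\lambda)$ over $X(\theta)$. For finite $u\subseteq\theta$ choose an enumerated set $S_u\subseteq\theta+\lambda$, of cardinality at most $\kappa$ and increasing with $u$, with $u\subseteq S_u$ and $f[Z(u)]\subseteq X(S_u)$. Color $u$ by the enumerated orders $S_v$ for $v\subseteq u$, the inclusions among them and of $v$ in $S_v$, and the embeddings $Z(v)\to X(S_v)$. There are at most $2^\kappa$ colors. Those given by Fact \ref{morley}(1) define $\Theta$, $\eta$ and the required map.
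\end{proof}

\section{Cubes}\label{s:cubes}

\begin{definition}\label{cube}
Let $u$ be a linear order with $n$ elements, where $1\leq n<\omega$. An \emph{$n$-cube} $X$ on $u$ consists of blueprints $X_s$ for $s\subseteq u$, commuting maps $X_s\to X_t$ for $s\subseteq t$, and points $b_i\in X_{\{i\}}(\emptyset)$, called \emph{marks}. We write the maps as inclusions. For every nonempty $s\subseteq u$ and every order $J$ we require:
\begin{enumerate}
\item[(a)] $b_{\min s}\notin X_{s\setminus\{\min s\}}(J)$;
\item[(b)] every point of $X_s(J)$ lies in $\cl(X_\emptyset(J)\cup\{b_i\mid i\in s\})$.
\end{enumerate}
An \emph{$n$-boundary} is defined in the same way, with $s$ ranging over the proper subsets of $u$. A $1$-boundary is just a blueprint, and its mark is only a name.

An \emph{extension} $D\to D'$ of boundaries on $u$ is a compatible family of maps $D_s\to D'_s$ preserving the marks.
\end{definition}

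A shift of a cube or boundary is again a cube or boundary, and $D\to D\Theta$ is an extension.

\begin{definition}
A \emph{top} over a boundary $D$ on $u$ is a blueprint $Z$ with compatible maps $D_s\to Z$, such that in $Z(J)$ we have
\begin{equation}\label{topc}
b_{\min u}\notin D_{u\setminus\{\min u\}}(J)\qquad\text{for every }J.
\end{equation}
When $|u|=1$, the top also specifies the mark, which must be a point of $Z(\emptyset)$.

Let $Z$ be a top over $D$ and let $D\to D'$ be an extension. An \emph{amalgam} of $Z$ and $D'$ is a top $Z'$ over $D'$ with a map $Z\to Z'$ that respects $D$ and the marks. The \emph{standard} amalgam of $Z$ and $D\Theta$ is $Z\Theta$.

Two tops over $D$ are \emph{equivalent} if they map into one blueprint by maps agreeing on $D$ and the marks. Two amalgams are \emph{equivalent} if they map into one blueprint by maps agreeing on $Z$ and $D'$. A top $Z$ of size at most $\kappa$ is \emph{$\kappa$-good} if, for every extension $D'$ of size at most $\kappa$, all amalgams of $Z$ and $D'$ are equivalent.
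\end{definition}

By Lemma \ref{universal}(1) these are equivalence relations. If the given data have size at most $\kappa$, we may pass to sub-blueprints and assume that the tops, amalgams and common targets do too.

\begin{theorem}\label{unique}
The following hold for all $n\geq1$ and all small $\kappa$.
\begin{enumerate}
\item[$(U_n)$] Any two tops over an $n$-boundary of size at most $\kappa$ are equivalent.
\item[$(G_n)$] If $X$ is an $n$-cube on $u$ of size at most $\kappa$, then $X_u$ is a $\kappa$-good top over the boundary of $X$.
\end{enumerate}
\end{theorem}

The proof is by induction on $n$, for all small $\kappa$ simultaneously. It consists of Lemmas \ref{start} and \ref{toshift} and Proposition \ref{step}.

\begin{lemma}\label{start}
$(U_1)$ holds, and $(G_n)$ implies $(U_{n+1})$.
\end{lemma}

\begin{proof}
Let $Z$ and $Z'$ be tops over a $1$-boundary $M$, with marks $c$ and $c'$. For $\theta<h(\kappa)$ there is a model in $\Sat_{\theta+\kappa}$ between $M(\theta)$ and $M(\theta+\lambda)$. It contains neither mark. By Lemma \ref{points}(2), $c$ and $c'$ have the same type over $M(\theta)$. So $Z(\theta)$ and $Z'(\theta)$ have an amalgam over $M(\theta)$ that identifies $c$ with $c'$. Now extract.

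Next let $Y$ be an $(n+1)$-boundary on $u\cup\{m\}$, where $m$ is the last element. Then $X=(Y_s)_{s\subseteq u}$ is an $n$-cube, and $D'=(Y_{s\cup\{m\}})_{s\subsetneq u}$ is an $n$-boundary extending the boundary of $X$. A top over $Y$ is the same thing as an amalgam of $X_u$ and $D'$.
\end{proof}

\begin{lemma}\label{toshift}
Assume $(G_k)$ for $1\leq k<n$. Let $\kappa$ be small and let $D$ be an $n$-boundary of size at most $\kappa$.
\begin{enumerate}
\item For every extension $D\to D'$ of size at most $\kappa$, there are a shift $\Theta$ of size at most $\kappa$ and an extension $g:D'\to D\Theta$ over $D$.
\item Suppose that a top $Z$ over $D$, of size at most $\kappa$, is not $\kappa$-good. Then for some shift $\Psi$ of size at most $\kappa$, there is an amalgam of $Z$ and $D\Psi$ that is not equivalent to $Z\Psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We define $g_s:D'_s\to D_s\Theta$ one $s$ at a time, treating subsets first. Whenever we replace $\Theta$ by some $\Theta\Theta'$, we compose the earlier maps with the canonical ones. For $s=\emptyset$ use Lemma \ref{universal}(2).

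Let $s\neq\emptyset$. The maps $g_t$ for $t\subsetneq s$ make $D_s\Theta$ an amalgam of $D_s$ and the boundary $(D'_t)_{t\subsetneq s}$. Here \eqref{topc} follows from (a) for $D\Theta$. Another such amalgam is $D'_s$. By $(G_{|s|})$ they have a common target, which we may take of size at most $\kappa$. Lemma \ref{universal}(2) maps that target into some $D_s\Theta\Theta'$ over $D_s\Theta$. This gives $g_s$.

(2) Let $Z_1$ and $Z_2$ be inequivalent amalgams of $Z$ and $D'$. Apply (1) twice, to get $g:D'\to D\Psi$ over $D$ and then $g':D\Psi\to D'\Theta$ over $D'$. Through $g'$, each $Z_\ell\Theta$ is an amalgam of $Z$ and $D\Psi$. Since $g'g$ is canonical, its restriction to $D'$ along $g$ is equivalent to $Z_\ell$. So $Z_1\Theta$ and $Z_2\Theta$ are inequivalent, and one of them is not equivalent to $Z\Psi$.
\end{proof}

\begin{proposition}\label{step}
$(U_n)$, together with $(G_k)$ for $1\leq k<n$, implies $(G_n)$.
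\end{proposition}

\begin{proof}
Fix an $n$-cube of size at most $\kappa$. Write $D$ for its boundary and $X$ for its top. We construct a continuous chain of shifts $\Phi_\alpha$, and a compatible continuous chain of tops $Z_\alpha$ over $D\Phi_\alpha$, for $\alpha\leq\kappa^+$. For $\alpha<\kappa^+$ they have size at most $\kappa$. Call $\alpha<\kappa^+$ \emph{good} if $Z_\alpha$ is $\kappa$-good.

For each finite increasing sequence $\sigma$ of good stages with last term $\alpha$, we also construct a map of tops over $D\Phi_\alpha$,
\[
e_\sigma:Z_\alpha\to X\Phi_{\alpha+1}.
\]
We require that $e_\sigma$ extend $e_\tau$ whenever $\tau$ is a nonempty initial segment of $\sigma$.

Let $\Phi_0=\id$ and $Z_0=X$. At limit stages take colimits, which preserve \eqref{topc}.

\smallskip
\emph{Suppose that $\alpha$ is not good.} By Lemma \ref{toshift}(2), choose a shift $\Psi$ and an amalgam $Z'$ of $Z_\alpha$ and $D\Phi_\alpha\Psi$, both of size at most $\kappa$, such that $Z'$ is not equivalent to $Z_\alpha\Psi$. Put
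\[
\Phi_{\alpha+1}=\Phi_\alpha\Psi\Psi,\qquad Z_{\alpha+1}=Z'\Psi .
\]
There are two natural embeddings $\Psi\to\Psi\Psi$, namely $\iota_1=\Psi\eta$ and $\iota_2=\eta\Psi$. They agree on $\id$. Restricting the boundary along $\iota_\ell$ makes $Z_{\alpha+1}$ into an amalgam $A_\ell$ of $Z_\alpha$ and $D\Phi_\alpha\Psi$. By naturality, $A_1$ is the image of the amalgam $Z'$ under $Z'\to Z'\Psi$. Likewise $A_2$ is the image of the standard amalgam under $Z_\alpha\Psi\to Z'\Psi$. Thus
\begin{equation}\label{twist}
A_1\text{ and }A_2\text{ are not equivalent.}
\end{equation}

\emph{Suppose that $\alpha$ is good.} Consider a sequence $\sigma$ with last term $\alpha$. If $\sigma=\langle\alpha\rangle$, then $Z_\alpha$ and $X\Phi_\alpha$ are equivalent tops by $(U_n)$. Otherwise $\sigma=\tau^\frown\langle\alpha\rangle$, where $\tau$ ends in a good $\beta<\alpha$. Then $e_\tau$ makes $X\Phi_\alpha$ an amalgam of $Z_\beta$ and $D\Phi_\alpha$. It is equivalent to the amalgam $Z_\alpha$, because $\beta$ is good.

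In either case $Z_\alpha$ maps as required into an extension of $X\Phi_\alpha$ of size at most $\kappa$. There are at most $\kappa$ sequences $\sigma$. Amalgamate all these extensions, and use Lemma \ref{universal}(2) to map the result into some $X\Phi_\alpha\Theta_\alpha$ over $X\Phi_\alpha$. Put $\Phi_{\alpha+1}=\Phi_\alpha\Theta_\alpha$ and $Z_{\alpha+1}=Z_\alpha\Theta_\alpha$. This completes the construction.

\begin{claim}
The good stages contain a club of $\kappa^+$.
\end{claim}

\begin{proof}
Write $\Phi=\Phi_{\kappa^+}$. Apply $(U_n)$ and Lemma \ref{universal}(2) at the small cardinal $\kappa^+$. We get a shift $\Theta$ and a map $e:Z_{\kappa^+}\to X\Phi\Theta$ of tops over $D\Phi$. The blueprint $X\Phi\Theta$ is the union of the continuous chain $\langle X\Phi_\alpha\Theta\mid\alpha<\kappa^+\rangle$. So for a club of $\delta$, $e$ maps $Z_\delta$ into $X\Phi_\delta\Theta$.

Suppose that such a $\delta$ is not good, and let $\Psi$, $\iota_\ell$ and $A_\ell$ be as at stage $\delta$. Regard $W=X\Phi_\delta\Psi\Theta$ as an amalgam of $Z_\delta$ and $D\Phi_\delta\Psi$, where $Z_\delta$ is mapped in by $e$ followed by $X\Phi_\delta\Theta\to W$. Each $\iota_\ell$ induces a map
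\[
W\longrightarrow X\Phi_\delta\Psi\Psi\Theta=X\Phi_{\delta+1}\Theta\subseteq X\Phi\Theta .
\]
On $X\Phi_\delta\Theta$ this map is the inclusion, so it agrees with $e$ on $Z_\delta$. On $D\Phi_\delta\Psi$ it is given by $\iota_\ell$, so it agrees with the structure maps of $A_\ell$ followed by $e$. Hence both $A_1$ and $A_2$ are equivalent to $W$. This contradicts \eqref{twist}.
\end{proof}

Choose good stages $\alpha_0<\alpha_1<\cdots$ whose supremum $\delta$ is good. The union of the maps $e_{\langle\alpha_0,\dots,\alpha_k\rangle}$ is a map $e':Z_\delta\to X\Phi_\delta$ of tops over $D\Phi_\delta$.

Evaluate $e'$ at the order $\lambda$. Its image is a saturated model of cardinality $\lambda$ that contains $D_\emptyset\Phi_\delta(\lambda)$ and the marks. By (b), the image contains every point of $X\Phi_\delta(\lambda)$. By Lemma \ref{points}(1), it is all of $X\Phi_\delta(\lambda)$.

It follows that two maps out of $X\Phi_\delta$ which agree after composition with $e'$ agree at $\lambda$. By naturality and injectivity they then agree at every finite order, so they are equal. Any two amalgams of $X\Phi_\delta$ with an extension of size at most $\kappa$ restrict along $e'$ to amalgams of $Z_\delta$, and these are equivalent. Therefore $X\Phi_\delta$ is $\kappa$-good.

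Finally, let $Y_1$ and $Y_2$ be amalgams of $X$ with an extension $D'$ of size at most $\kappa$. Then $Y_1\Phi_\delta$ and $Y_2\Phi_\delta$ are amalgams of $X\Phi_\delta$ and $D'\Phi_\delta$, so they are equivalent. Composing with the canonical maps shows that $Y_1$ and $Y_2$ are equivalent.
\end{proof}

This proves Theorem \ref{unique}. We turn to the existence of cubes.

\begin{lemma}\label{swallow}
Let $Z$ be a top over an $n$-boundary $D$, both of size $\chi$, with marks $\bar b$. There are a shift $\Theta$ and an amalgam of $Z$ and $D\Theta$, both of size $\chi$, in which every point of $Z(J)$ lies in $\cl(D_\emptyset\Theta(J)\cup\bar b)$, for all $J$.
\end{lemma}

\begin{proof}
Let the index order be $u=\{1,\dots,n\}$. Write $M=D_\emptyset$ and $b_{>i}=\{b_{i+1},\dots,b_n\}$.

For $\theta<h(\chi)$, place $Z(\theta+\lambda)$ in $\C$ over $M_*$. Choose $M^\theta\in\Sat_{\theta+\chi}$ between $M(\theta)$ and $M(\theta+\lambda)$. For each $i$, the model $D_{\{i+1,\dots,n\}}(\theta+\lambda)$ contains $M^\theta\cup b_{>i}$ and omits $b_i$. This is \eqref{topc} for $i=1$ and (a) for $i>1$. Let $M'$ be given by Lemma \ref{points}(3), applied to $M^\theta$, $\bar b$ and $Z(\theta)$. By conjugation there are models $P_i$ containing $M'\cup b_{>i}$ with $b_i\notin P_i$.

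Now extract. For each finite $v\subseteq\theta$ and each point $c\in Z(v)$, include in $M'_v$ a set of size at most $\chi$ witnessing that $c\in\cl(M'\cup\bar b)$. We obtain a blueprint $Z'$ extending $Z$ and sub-blueprints $M\subseteq M'\subseteq P_i\subseteq Z'$, all of size $\chi$. For every $J$ we have $b_{>i}\subseteq P_i(J)$ and $b_i\notin P_i(J)$, and every point of $Z(J)$ lies in $\cl(M'(J)\cup\bar b)$.

By Lemma \ref{universal}(2) there are maps $M'\to M\Theta$ over $M$, and $f_\emptyset:M\Theta\to M'\Theta'$ over $M'$. Thus the image of $f_\emptyset$ contains $M'$. Start with $W=Z'\Theta'$. By induction on the nonempty proper subsets $s$ of $u$, enlarging $W$ as needed, we find compatible maps $f_s:D_s\Theta\to W$ extending the given maps $D_s\to Z$.

Let $s\subseteq u$ be nonempty, let $i=\min s$ and $t=s\setminus\{i\}$, and suppose that $f_t$ is defined. For finite $J$, every point of $f_t[D_t\Theta(J)]$ lies in $\cl(M'\Theta'(J)\cup b_{>i})$, by (b). This closure is contained in the saturated model $P_i\Theta'(J+\lambda)$, which omits $b_i$. So
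\begin{equation}\label{outside}
b_i\notin f_t[D_t\Theta(J)]\qquad\text{for every }J.
\end{equation}
If $s\neq u$, then by \eqref{outside} $W$ is an amalgam of $D_s$ and $(D_r\Theta)_{r\subsetneq s}$. By $(G_{|s|})$ it is equivalent to $D_s\Theta$, which gives $f_s$. For $s=u$, \eqref{outside} says that the final $W$ is a top over $D\Theta$. This is the required amalgam.
\end{proof}

\begin{proposition}\label{exist}
There is a functor $u\mapsto R_u$ from finite linear orders to blueprints of size $\chi$, and a point $b\in R_1(\emptyset)$, such that for each nonempty $u$ the family $(R_s)_{s\subseteq u}$, marked by the images of $b$, is a cube.
\end{proposition}

\begin{proof}
Start with $R_\emptyset=F$. Suppose that $R$ is defined on the orders with at most $n$ elements. Its values on the proper subsets of $n+1$ form an $(n+1)$-boundary $Y$.

This boundary has a top. For $n=0$, extract from samples consisting of $F(\theta)$ and a point outside it. For $n\geq1$, split $Y$ as in the proof of Lemma \ref{start}, into an $n$-cube with top $X$ and boundary $D$, and an extension $D'$ of $D$. Lemma \ref{toshift}(1) gives an extension $D'\to D\Theta$ over $D$. This makes $X\Theta$ a top over $Y$.

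Apply Lemma \ref{swallow} $\omega$ times and take the colimit. We get a shift $\Phi_n$ and a top over $Y\Phi_n$ satisfying (b), that is, a cube with boundary $Y\Phi_n$. Replace each $R_s$ by $R_s\Phi_n$, and let $R_{n+1}$ be the new top. Its structure maps extend the functor to orders with $n+1$ elements.

After $\omega$ steps take colimits. Each cube has then been replaced by its shift under the composite of the later $\Phi_n$, and so it is still a cube.
\end{proof}

\section{Upward Categoricity Transfer}\label{s:up}

The cubes give exactly the instance of tameness that the argument of \cite{GV1} needs.

\begin{theorem}\label{bigmin}
For every $\mu\geq\chi$ there is $N\in\K_\mu$ extending $M_*$ over which $p$ has at most one non-algebraic extension.
\end{theorem}

\begin{proof}
Take $R$ from Proposition \ref{exist}. For a linear order $I$, let $R_I$ be the colimit of the $R_u$ over the finite $u\subseteq I$. Put $N=R_\mu(\omega)$. The marks are distinct by (a), so $\|N\|=\mu$. Let $c\notin N$ be a point, and let $N'\in\K_\mu$ contain $N\cup\{c\}$.

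For infinite $\theta<h(\mu)$, amalgamate $N'$ and $R_\mu(\omega+\theta)$ over $N$. We may arrange that $c\notin R_\mu(\omega+\theta)$. To see this, suppose that $c$ lies in both $R_\mu(s\cup v)$ and $R_\mu(s\cup v')$, where $s\subseteq\omega$ is finite and $v<v'$ are finite subsets of the summand $\theta$. Consider an order embedding that fixes $s\cup v'$ and moves $v$ into $\omega$. The induced map fixes $c$ and sends it into $N$, which is impossible. So it suffices to replace $\theta$ by a final segment.

Replace $R$ by its shift under $J\mapsto\omega+J$, so that now $N=R_\mu(\emptyset)$. Extraction gives a blueprint $Z$ extending $R_\mu$, with $N'\lk Z(\emptyset)$ and $c\notin R_\mu(J)$ for all $J$.

Add a new first element $*$ to the order $\mu$. Well-order the finite subsets $u$ of $\mu$ so that subsets come first. By induction along this order we enlarge $Z$ and construct compatible maps $f_u:R_{\{*\}\cup u}\to Z$ that extend the inclusion of $R_u$ and send $b_*$ to $c$. At limit stages we take colimits.

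At the step for $u$, the earlier maps, the inclusion of $R_u$ and the point $c$ make $Z$ a top over the boundary of the cube on $\{*\}\cup u$. Indeed, \eqref{topc} says that $c\notin R_u(J)$. By $(U_{|u|+1})$, this top is equivalent to $R_{\{*\}\cup u}$. So $f_u$ exists after enlarging $Z$.

The union of the $f_u$, evaluated at $\emptyset$, is a $\K$-embedding of $R_{\{*\}\cup\mu}(\emptyset)$ into an extension of $N'$. It fixes $N$ and sends $b_*$ to $c$. Hence $\tp(c/N)=\tp(b_*/N)$, and the latter type does not depend on $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{down} covers the cardinals from $H_1$ to $\lambda$. We show by induction on $\mu\geq\lambda$ that every model of cardinality $\mu$ is saturated. This holds for $\mu=\lambda$.

Suppose that it holds for $\mu$. Then every $M\in\K_\mu$ extending $M_*$ is isomorphic over $M_*$ to the model of Theorem \ref{bigmin}. So $p$ has at most one non-algebraic extension to each such $M$. All models of cardinality $\mu$ are $\lambda$-saturated, so by Lemma \ref{points}(1) every proper extension of $M$ in $\K_\mu$ contains a new point. Thus Fact \ref{gvsat} applies to the non-algebraic extension of $p$ to $M$. Every extension of $M$ of cardinality $\mu^+$ therefore realizes all types over $M$. As $\K$ is categorical in $\mu$, the same is true for every $M\in\K_\mu$. So all models of cardinality $\mu^+$ are saturated.

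Now let $\mu>\lambda$ be a limit cardinal, and let $M\lk N$ with $\|M\|<\|N\|=\mu$. There is a model of cardinality $(\|M\|+\lambda)^+$ between $M$ and $N$. It is saturated by induction, so $N$ realizes every type over $M$.
\end{proof}

\section{Implications and Open Problems}\label{s:open}

\begin{corollary}\label{tame}
Let $\K$ have amalgamation and joint embedding and be categorical in a successor $\lambda>\beth_{H_1}$. Then $\K$ is $\chi$-tame for some $\chi<H_1$. Moreover, the categoricity cardinals of $\K$ above $\LS(\K)$ form an end segment of the cardinals.
\end{corollary}

\begin{proof}
Hypothesis \ref{hyp} holds, since $\K$ has arbitrarily large models. By Theorem \ref{downsat} and the proof of Theorem \ref{main}, every $\LS(\K)^+$-saturated model is saturated. This includes all models of cardinality at least $\chi_0$, where $\chi_0<H_1$. Fact \ref{wtame} applies with any successor above $\lambda$ in place of $\lambda$, and a single value $\chi_1<H_1$ works for unboundedly many of these successors. Take $\chi=\max\{\chi_0,\chi_1\}$.

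If $\K$ is categorical in $\mu>\LS(\K)$, its model of cardinality $\mu$ is saturated. So every larger model is $\LS(\K)^+$-saturated, and hence saturated.
\end{proof}

The next corollary is the only place where we use \cite{OA1}. We need the theorem quoted in the introduction: an AEC categorical in unboundedly many cardinals is categorical on a tail. We also use a result from \cite[Section 9]{Va1}: an $\LS(\K)$-tame AEC with amalgamation and no maximal models that is categorical in some cardinal above $\LS(\K)$ is categorical in unboundedly many cardinals.

\begin{corollary}\label{limit}
Let $\K$ have amalgamation, joint embedding and no maximal models, and let $\K$ be categorical in some $\lambda>\LS(\K)$, not necessarily a successor. Suppose that either $\K$ is categorical in unboundedly many cardinals, or $\K$ is $\chi$-tame for some $\chi$ with $\LS(\K)\leq\chi<\lambda$. Then $\K$ is categorical in every $\mu\geq\min\{\lambda,H_1\}$.
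\end{corollary}

\begin{proof}
The second alternative implies the first, by the result from \cite{Va1} applied to $\K_{\geq\chi}$. By \cite{OA1}, $\K$ is then categorical in a successor above $\beth_{H_1}$. Apply Theorem \ref{main} and Corollary \ref{tame}.
\end{proof}

For $\chi=\LS(\K)$ this already follows from \cite{OA1} and \cite{Va1}. What we add is that the threshold does not depend on $\chi$, and that the first alternative needs no tameness. In particular, the phenomenon found in \cite{OA2} cannot occur in a class with amalgamation.

Granting \cite{OA1}, Corollaries \ref{tame} and \ref{limit} show that for classes with amalgamation and joint embedding, Conjecture \ref{conj} is equivalent to the assertion that categoricity in some $\lambda\geq H_1$ implies $\chi$-tameness for some $\chi<H_1$. Two cases of it remain open in ZFC.

\begin{question}
Does Theorem \ref{main} hold when $\lambda$ is a limit cardinal?
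\end{question}

The successor hypothesis is used to exclude Vaughtian pairs in Corollary \ref{novp}. In Proposition \ref{step}, their absence is what makes the map $e'$ onto.

\begin{question}
Can $\beth_{H_1}$ be replaced by $H_1$ in Theorem \ref{main}?
\end{question}

The larger bound is needed to apply Morley's method below $\lambda$ to blueprints whose size is a finite successor of the weak tameness cardinal $\chi$.

\end{document}
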